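\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gL}{\Lambda}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\title{Detecting torsion-generated groups up to commensurability}
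\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a complete abstract commensurability invariant for the one-ended, non-Fuchsian hyperbolic groups with no rigid vertex group in their JSJ decomposition. The invariant is a finite weighted graph, computable in polynomial time from the numerical data of the decomposition. We prove that such a group is commensurable to a group generated by finite-order elements, or equivalently to a Coxeter group, exactly when this graph is a tree. We also determine when it is commensurable to a right-angled Coxeter group, which answers a question of Dani, Stark and Thomas. The same criteria, applied to a coarser graph, solve the corresponding quasi-isometry problems and correct a theorem of Stark. Finally, each quasi-isometry class of these groups contains infinitely many commensurability classes in which no group is generated by finite-order elements.
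\end{abstract}

\maketitle

\section{Introduction}

Being generated by finite-order elements, or \emph{torsion-generated}, is a property that a group can lose on passing to a finite-index subgroup. It is therefore natural to ask which groups are \emph{commensurable} to a torsion-generated group, in the sense that the two groups have isomorphic finite-index subgroups. We answer this question, and its analogues for Coxeter groups and right-angled Coxeter groups, in the class $\cC$ of one-ended, non-Fuchsian hyperbolic groups whose JSJ decomposition, in the sense of Bowditch~\cite{bowditch}, has only two-ended and maximal hanging Fuchsian vertex groups. This class includes the geometric amalgams of free groups of Lafont~\cite{lafont}.

Malone~\cite{malone} and Cashen--Martin~\cite{cashenmartin} showed that the JSJ tree classifies the groups in $\cC$ up to quasi-isometry. Building on this, Stark~\cite{stark18} studied which of them are quasi-isometric to a torsion-generated group. Much less was known about commensurability. Crisp--Paoluzzi~\cite{crisppaoluzzi}, Malone~\cite{malone}, Stark~\cite{stark17} and Dani--Stark--Thomas~\cite{dst} treated special families, the last of these papers covering the geometric amalgams whose JSJ graph is a tree of diameter at most four. Stark \cite[Section~6]{stark18} found two necessary conditions that apply without a bound on the diameter, and recorded the classification in $\cC$ as an open problem. Our first theorem solves it.

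To $G\in\cC$ we attach a finite bipartite graph $\gL(G)$, namely the JSJ graph with parallel edges merged. Its vertex set is $V_1\sqcup V_2$, where $V_1$ corresponds to the two-ended vertex groups. The edge joining $c\in V_1$ to $v\in V_2$ has an \emph{index}, the number of lifts of $v$ adjacent to a given lift of $c$ in the JSJ tree. Each $v\in V_2$ has the \emph{weight} $\chi(G_v)/\chi(G)$. In Section~\ref{sec:graphs} we define coverings between such weighted graphs and show that $\gL(G)$ covers a unique minimal one, denoted $\cM(G)$.

\begin{thm}\label{thm:class}
Groups $G,G'\in\cC$ are commensurable if and only if the weighted graphs $\cM(G)$ and $\cM(G')$ are isomorphic. Every minimal weighted graph is $\cM(G)$ for some $G\in\cC$, and $\cM(G)$ can be computed from $\gL(G)$ in polynomial time.
\end{thm}

One difficulty is that a branching curve in a common finite cover of two spaces may cover its two images with unrelated degrees, so there is no given length for a commensuration to preserve. We obtain suitable lengths by minimizing a convex energy, and we alternate this minimization with the degree refinement of Angluin~\cite{angluin} and Leighton~\cite{leighton}.

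The graph $\cM(G)$ detects the torsion-generated groups in a commensurability class. Say that two edges \emph{face each other} if they are the first and last edges of an embedded path with both endpoints in $V_1$. The \emph{reduced index} of an edge at $t\in V_1$ is half its index if every edge at $t$ has even index, and is its index otherwise. Consider the following conditions on a graph with indices, where $1$ counts as a power of~$2$.
\begin{itemize}
\item[(T)] It is a tree.
\item[(R)] It is a tree, and no two edges whose indices are not powers of $2$ face each other.
\item[(S)] It is a tree, and no two edges of reduced index greater than $1$ face each other.
\item[(A)] It is a tree, and no two edges of index greater than $1$ face each other.
\end{itemize}

\begin{thm}\label{thm:comm}
Let $G\in\cC$.
\begin{enumerate}
\item The following are equivalent: $G$ is commensurable to a Coxeter group; $G$ is commensurable to a torsion-generated group; $G$ is commensurable to a group whose JSJ graph is a tree; $\cM(G)$ satisfies {\rm (T)}.
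\item $G$ is commensurable to a right-angled Coxeter group if and only if $\cM(G)$ satisfies {\rm (R)}.
\item $G$ is commensurable to a right-angled Coxeter group whose defining graph has no triangle and no subdivided $K_4$ as a subgraph if and only if $\cM(G)$ satisfies {\rm (S)}.
\item $G$ is commensurable to a geometric amalgam of free groups whose JSJ graph is a tree if and only if $\cM(G)$ satisfies {\rm (A)}.
\end{enumerate}
\end{thm}

Dani--Stark--Thomas \cite[Question~1.3]{dst} asked which geometric amalgams of free groups are commensurable to right-angled Coxeter groups; see also \cite[Question~6.6]{dani}. They showed that it suffices for the JSJ graph to be a tree \cite[Theorem~1.16]{dst}. Part (2) answers the question for arbitrary defining graphs. Part (3) concerns the restriction on defining graphs that they mention; see Remark~\ref{rem:induced} for its exact scope.

The \emph{graph of blocks} $\cB(G)$, introduced in \cite{stark18}, is the quotient of the JSJ tree by its full automorphism group. Its edges have indices, defined as for $\gL(G)$.

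\begin{thm}\label{thm:qi}
All four parts of Theorem~\ref{thm:comm} hold with ``quasi-isometric'' in place of ``commensurable'' and $\cB(G)$ in place of $\cM(G)$.
\end{thm}

This corrects the main theorem of \cite{stark18}. Conditions (M1) and (M2) of \cite[Theorem~1.1]{stark18} together say that $\cB(G)$ satisfies (A), and they are asserted there to characterize quasi-isometry both to a torsion-generated group and to a right-angled Coxeter group. The argument given establishes part (4) of Theorem~\ref{thm:qi}. However, it overlooks edge groups that are proper subgroups of the adjacent two-ended vertex group, and Example~\ref{ex:counter} is a right-angled Coxeter group that violates (M2). Moreover, the two properties differ: Example~\ref{ex:notracg} is a Coxeter group in $\cC$ that is not quasi-isometric to any right-angled Coxeter group.

Stark also constructed a group in $\cC$ that is quasi-isometric, but not commensurable, to a torsion-generated group, and she proved that the quasi-isometry class of a torsion-generated group in $\cC$ splits into infinitely many commensurability classes \cite[Theorems~1.2 and~1.4]{stark18}. Our last theorem contains both results.

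\begin{thm}\label{thm:many}
Every quasi-isometry class in $\cC$ contains infinitely many commensurability classes that contain no torsion-generated group.
\end{thm}

\subsection*{Outline}
Section~\ref{sec:prelims} collects background. The minimal graph is constructed in Section~\ref{sec:graphs}, and Theorem~\ref{thm:class} is proved in Section~\ref{sec:class}. Theorems~\ref{thm:comm} and~\ref{thm:qi} are proved together in Section~\ref{sec:char}, and Theorem~\ref{thm:many} in Section~\ref{sec:many}.

\section{Preliminaries}\label{sec:prelims}

\subsection{The JSJ tree}

All groups are finitely generated. A \emph{bounded Fuchsian group} is a non-elementary group with a proper action on $\Hy^2$, possibly with finite kernel, that is convex cocompact but not cocompact. Its \emph{peripheral subgroups} are the stabilizers of the boundary lines of the convex hull of the limit set. They are two-ended and of infinite index, distinct ones have finite intersection, and the maximal finite normal subgroup of each is the kernel of the action. A bounded Fuchsian group is virtually free. Its Euler characteristic $\chi$ is a negative rational number, which is multiplied by the index on passing to a finite-index subgroup.

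\begin{defn}
A cocompact, type-preserving action of a group $G$ on a bipartite tree $\cT$ with vertex set $V_1(\cT)\sqcup V_2(\cT)$ is \emph{admissible} if
\begin{enumerate}
\item each $c\in V_1(\cT)$ has finite valence at least three and two-ended stabilizer $G_c$;
\item for each $v\in V_2(\cT)$ the stabilizer $G_v$ is bounded Fuchsian, and $e\mapsto G_e$ is a bijection from the edges at $v$ to the peripheral subgroups of $G_v$.
\end{enumerate}
\end{defn}

By \cite[Theorems~0.1 and~5.28]{bowditch}, the action of $G\in\cC$ on its \emph{JSJ tree} $\cT_G$ is minimal and admissible. (Vertices of valence two occur in Bowditch's tree only next to rigid vertices; see the summary in \cite[Section~2.3]{danithomas}.) The quotient $G\backslash\cT_G$ is the \emph{JSJ graph}. The tree and its vertex types are defined from the topology of $\partial G$. Hence $\cC$ is closed under quasi-isometry, and a finite-index subgroup of $G$ has JSJ tree $\cT_G$ with the restricted action.

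\begin{thm}[{\cite{malone,cashenmartin}; see \cite[Section~3]{stark18}}]\label{thm:mcm}
Two groups in $\cC$ are quasi-isometric if and only if their JSJ trees are isomorphic.
\end{thm}

\subsection{$P$-manifolds and their covers}

A \emph{$P$-manifold} is a connected space $X$ built from finitely many circles $X_c$ and finitely many compact connected surfaces $X_v$ with nonempty boundary and negative Euler characteristic. Each boundary component is attached to one of the circles by a homeomorphism, and at least three are attached to each circle. The surfaces need not be orientable. The group $\pi_1(X)$ is a \emph{geometric amalgam of free groups}. It lies in $\cC$, and its JSJ tree is the Bass--Serre tree of this decomposition; see \cite[Section~4.1]{malone} and \cite[Section~2.3]{stark18}.

Call $X$ \emph{standard} if the surfaces have positive genus, and the surfaces and circles are oriented so that every attaching map preserves orientation.

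\begin{lemma}[{Neumann \cite[Lemma~3.2]{neumann}}]\label{lem:neumann}
Let $\Sigma$ be a compact connected orientable surface of positive genus. Let $d\geq1$, and choose a partition of $d$ for each boundary component. There is a connected $d$-fold cover of $\Sigma$ with these boundary degrees if and only if the total number of parts has the parity of $d\chi(\Sigma)$.
\end{lemma}

The next lemma is well known in various forms; we prove the version we need.

\begin{lemma}\label{lem:standard}
Suppose $G$ acts admissibly on $\cT$. Then some finite-index subgroup of $G$ is the fundamental group of a standard $P$-manifold. Moreover, $G\in\cC$ and $\cT$ is its JSJ tree.
\end{lemma}

\begin{proof}
For $v\in V_2(\cT)$ choose, $G$-equivariantly, a torsion-free finite-index normal subgroup $N_v$ of $G_v$ whose convex core $\Sigma_v$ is an orientable surface of positive genus. For $c\in V_1(\cT)$, let $Z_c$ be the intersection of $G_c$ with the groups $N_v$ for all neighbors $v$ of $c$. This is an infinite cyclic normal subgroup of $G_c$. For an edge $e=cv$ put $k_e=[N_v\cap G_e:Z_c]$. This number depends only on the boundary component of $\Sigma_v$ corresponding to $e$.

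Apply Lemma~\ref{lem:neumann} with $d$ an even multiple of the product of these numbers. It gives a cover of $\Sigma_v$ in which every circle over the boundary component corresponding to $e$ has degree $k_e$. The associated subgroup $L_v\leq N_v$ satisfies $L_v\cap G_e=Z_c$ for every edge $e=cv$ at $v$. By equivariance, so do its conjugates in $G_v$. Thus $G_e$ acts on both $G_v/L_v$ and $G_c/Z_c$ with all point stabilizers equal to $Z_c$.

Taking disjoint unions of copies of these sets, we make the vertex groups of the quotient graph of groups act on finite sets of a common size. The two $G_e$-sets at the ends of each edge are then isomorphic. Use such isomorphisms to identify the sets along a maximal subtree and to define the action of the stable letters. We obtain an action of $G$ on a finite set. Let $H$ be a point stabilizer. Then $H_c=H_e=Z_c$ for every edge $e$ at $c$, and each $H_v$ is conjugate to one of the groups $L_u$. So $H$ is the fundamental group of a $P$-manifold with orientable surfaces of positive genus and Bass--Serre tree $\cT$.

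Orient the surfaces and circles arbitrarily. The attaching maps that reverse orientation define a $\Z/2$-valued cocycle on the graph $H\backslash\cT$. It is a coboundary on a cover of degree at most two, and the corresponding cover of the $P$-manifold is standard after reorienting some pieces.

Finally, $H\in\cC$ has JSJ tree $\cT$, so $G\in\cC$ and $\cT_G=\cT$. The two actions of $G$ on this tree agree, because a vertex is determined by the limit set of its stabilizer.
\end{proof}

\section{Weighted graphs and their refinement}\label{sec:graphs}

\subsection{Foldings and coverings}

\begin{defn}
An \emph{indexed graph} is a finite connected bipartite graph without multiple edges, with vertex set $V_1\sqcup V_2$, in which each edge $cv$ with $c\in V_1$ and $v\in V_2$ has a positive integer \emph{index} $n(c,v)$. We set $n(c,v)=0$ if $c$ and $v$ are not adjacent, and we require $\sum_v n(c,v)\geq3$ for every $c\in V_1$. A \emph{weighted graph} is an indexed graph with a function $w\colon V_2\to\Q_{>0}$ of total sum $1$. Isomorphisms preserve all of this structure.
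\end{defn}

A set used as an argument denotes a sum. For instance, $n(c,F)=\sum_{v\in F}n(c,v)$.

\begin{defn}
Let $G\in\cC$. The vertices of the weighted graph $\gL(G)$ are the $G$-orbits of vertices of $\cT_G$. The index $n(c,v)$ is the number of vertices in the orbit $v$ adjacent to a fixed vertex in the orbit $c$, and $w(v)=\chi(G_v)/\sum_{u\in V_2}\chi(G_u)$. The indexed graph $\cB(G)$ is defined in the same way from the orbits of $\Aut(\cT_G)$, without weights.
\end{defn}

In $\gL(G)$, the index $n(c,v)$ is the sum of $[G_c:G_e]$ over the edges $e$ of the JSJ graph from $c$ to $v$. For a $P$-manifold it is the number of boundary components of $X_v$ attached to $X_c$.

\begin{defn}
Let $p\colon\gL\to\Delta$ be a type-preserving surjection between the vertex sets of two indexed graphs. Below, $c$, $v$, $t$ and $f$ range over $V_1(\gL)$, $V_2(\gL)$, $V_1(\Delta)$ and $V_2(\Delta)$ respectively. The map $p$ is a \emph{folding} if
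\begin{itemize}
\item[(C0)] $v$ has a neighbor in $p^{-1}(t)$ whenever $t$ is adjacent to $p(v)$;
\item[(C1)] $n(c,p^{-1}(f))=n(p(c),f)$.
\end{itemize}
If the graphs are weighted, $p$ is a \emph{covering} if it satisfies (C1) and
\begin{itemize}
\item[(C2)] $w(p^{-1}(f))=w(f)$;
\item[(C3)] there is a \emph{length function} $\ell\colon V_1(\gL)\to\Q_{>0}$ such that, for all $t$ and $v$,
\[ \sum_{c\in p^{-1}(t)}\ell(c)\,\frac{n(c,v)}{w(v)}=\frac{n(t,p(v))}{w(p(v))}. \]
\end{itemize}
A weighted graph is \emph{minimal} if every covering with that graph as domain is injective, and hence an isomorphism.
\end{defn}

Condition (C3) implies (C0), so coverings are foldings. A composition of foldings is a folding, and so is the natural map $\gL(G)\to\cB(G)$. A folding sends edges to edges, and every edge at $p(x)$ lifts to an edge at $x$. Foldings are an indexed version of the weak coverings of Behrstock--Neumann~\cite{bn}, whose use of minimal graphs to classify graph manifold groups up to quasi-isometry is a model for this section.

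Given a covering and a vertex $t$, choose $f$ adjacent to $t$, multiply (C3) by $w(v)$, and sum over $v\in p^{-1}(f)$. By (C1) and (C2), this gives
\begin{equation}\label{eq:length}
\ell(p^{-1}(t))=1.
\end{equation}

\begin{lemma}\label{lem:fold}
Let $G,G'\in\cC$. If $\gL(G)$ and $\gL(G')$ fold onto the same indexed graph $\Delta$, then $G$ and $G'$ are quasi-isometric. Also, every folding with domain $\cB(G)$ is injective.
\end{lemma}

\begin{proof}
Color the vertices of $\cT_G$ and $\cT_{G'}$ by their images in $\Delta$. A vertex of color $t\in V_1$ has $n(t,f)$ neighbors of color $f$. A vertex of color $f\in V_2$ has countably infinitely many neighbors of color $t$ if $n(t,f)>0$, and none otherwise. So, given vertices $x\in\cT_G$ and $x'\in\cT_{G'}$ of the same color, we can build a color-preserving isomorphism taking $x$ to $x'$, one sphere at a time. Theorem~\ref{thm:mcm} gives the first claim. For the second, apply this with $G'=G$ to the composition $\gL(G)\to\cB(G)\to\Delta$: vertices of the same color lie in one orbit of $\Aut(\cT_G)$.
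\end{proof}

\subsection{The minimal graph}

Let $\gL$ be a weighted graph and let $T\subset V_1$ be nonempty. For a probability vector $\lambda$ on $T$, define its \emph{density} at $v\in V_2$ and its \emph{energy} by
\[ \rho_\lambda(v)=\sum_{c\in T}\lambda(c)\,\frac{n(c,v)}{w(v)},
\qquad \cE(\lambda)=\sum_{v\in V_2}w(v)\,\rho_\lambda(v)^2. \]
For a $P$-manifold, $\lambda$ assigns lengths to the circles in $T$, and $\rho_\lambda(v)$ measures the resulting boundary length of $X_v$ per unit area.

The functions $\rho_\lambda$ form a rational polytope, on which the energy is a positive definite rational quadratic form. So all minimizers $\lambda$ of the energy have the same density, which we call $\rho_T$. It is rational, being the orthogonal projection of the origin to the affine hull of a face. Hence the minimizers form a rational polytope. Let $T^+\subset T$ be the union of their supports. The average of the vertices of this polytope is a rational minimizer with support exactly $T^+$.

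\begin{lemma}\label{lem:energy}
Let $p\colon\gL\to\Delta$ be a covering, let $T\subset V_1(\Delta)$ be nonempty, and let $U=p^{-1}(T)$. Then $\rho_U=\rho_T\circ p$ and $U^+=p^{-1}(T^+)$.
\end{lemma}

\begin{proof}
For a probability vector $\lambda$ on $U$, put $p_*\lambda(t)=\lambda(p^{-1}(t))$. By (C1),
\[ \rho_{p_*\lambda}(f)=\sum_{v\in p^{-1}(f)}\frac{w(v)}{w(f)}\,\rho_\lambda(v). \]
By (C2) the right side is an average, so convexity gives $\cE(p_*\lambda)\leq\cE(\lambda)$.

For a probability vector $\mu$ on $T$, put $p^*\mu(c)=\ell(c)\mu(p(c))$. This is a probability vector on $U$ by \eqref{eq:length}. By (C3) we have $\rho_{p^*\mu}=\rho_\mu\circ p$, and then $\cE(p^*\mu)=\cE(\mu)$ by (C2).

The two minimal energies are therefore equal, and both $p_*$ and $p^*$ send minimizers to minimizers. Applying $p^*$ gives $\rho_U=\rho_T\circ p$ and, since $\ell$ is positive, $p^{-1}(T^+)\subset U^+$. Applying $p_*$ gives $p(U^+)\subset T^+$.
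\end{proof}

\begin{construction}\label{const:refine}
Let $\gL$ be a weighted graph. Start with the partition $\cP_0=\{V_1,V_2\}$ of its vertices, and refine $\cP_k$ to $\cP_{k+1}$ by the following rules.
\begin{enumerate}
\item Vertices $c,c'$ of a block $T\subset V_1$ stay together exactly when $n(c,F)=n(c',F)$ for every block $F\subset V_2$ of $\cP_k$, and both or neither of them lie in $T^+$.
\item Vertices $v,v'$ of a block $F\subset V_2$ stay together exactly when $\rho_T(v)=\rho_T(v')$ for every block $T\subset V_1$ of $\cP_k$.
\end{enumerate}
The sequence stabilizes at a partition $\cP$. Let $\gL_{\min}$ be the weighted graph whose vertices are the blocks of $\cP$, with weights $w(F)$ and with indices $n(T,F)=n(c,F)$ for any $c\in T$.
\end{construction}

\begin{prop}\label{prop:min}
Let $\gL$ be a weighted graph.
\begin{enumerate}
\item The quotient map $\gL\to\gL_{\min}$ is a covering.
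\item If $\gL$ covers $\Delta$, then $\gL_{\min}\cong\Delta_{\min}$.
\item Up to isomorphism, $\gL_{\min}$ is the unique minimal graph covered by $\gL$.
\item With indices and weights written in binary, $\gL_{\min}$ is computable in polynomial time.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Conditions (C1) and (C2) hold by definition. Let $T\subset V_1$ be a block of $\cP$. Since $T^+$ is nonempty and $\cP$ is stable, $T^+=T$. Define $\ell$ on $T$ to be a rational minimizer with full support. By stability, $\rho_T$ is constant on each block $F\subset V_2$. Since
\[ \sum_{v\in F}w(v)\rho_T(v)=\sum_{c\in T}\ell(c)\,n(c,F)=n(T,F), \]
the constant is $n(T,F)/w(F)$. This is (C3).

(2) Let $p\colon\gL\to\Delta$ be a covering. If $\cP_k(\gL)$ is the preimage of $\cP_k(\Delta)$, then by (C1) and Lemma~\ref{lem:energy} all the data used to refine it are pulled back from $\Delta$. By induction, $\cP(\gL)$ is the preimage of $\cP(\Delta)$. The resulting bijection of blocks preserves indices by (C1) and weights by (C2).

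(3) If $\gL_{\min}$ covers $\Delta$, then $\Delta$ covers $\Delta_{\min}\cong\gL_{\min}$ by (1) and (2). Counting vertices shows that both coverings are injective, so $\gL_{\min}$ is minimal. If $\gL$ covers a minimal graph $\Delta$, then $\Delta\cong\Delta_{\min}\cong\gL_{\min}$.

(4) There are at most $|V_1|+|V_2|$ rounds, and each works with the original indices and weights. Finding $\rho_T$ is a convex quadratic program, which can be solved exactly in polynomial time~\cite{ktk}. Whether $c\in T^+$ is then decided by the linear program that maximizes $\lambda(c)$ subject to $\rho_\lambda=\rho_T$.
\end{proof}

\begin{defn}
For $G\in\cC$, let $\cM(G)=\gL(G)_{\min}$.
\end{defn}

\begin{example}
Let $V_1=\{c_1,\dots,c_4\}$ and $V_2=\{v_1,\dots,v_4\}$, with an edge $c_iv_j$ of index $1$ whenever $i\neq j$. If every weight is less than $1/3$, then $\ell(c_i)=1-3w(v_i)$ is a length function for the map onto a single edge of index $3$. By Theorems~\ref{thm:class} and~\ref{thm:comm}, all groups with such a graph are commensurable to one right-angled Coxeter group. In contrast, if the weights are proportional to $1,2,4,8$, then the argument of Section~\ref{sec:many} shows that the minimal graph contains a cycle.
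\end{example}

\section{Classification up to commensurability}\label{sec:class}

\subsection{Finite-index subgroups}

\begin{lemma}\label{lem:subgroup}
If $H$ has finite index in $G\in\cC$, then the natural map $p\colon\gL(H)\to\gL(G)$ is a covering. Consequently $\cM(H)\cong\cM(G)$.
\end{lemma}

\begin{proof}
Condition (C1) is immediate, since the two groups have the same JSJ tree. Let $D=[G:H]$. For a vertex or edge $x$ of the tree put $d(x)=[G_x:H_x]$, which depends only on the $H$-orbit of $x$. We use the following count twice: if a group $P$ acts transitively on a set and $Q\leq P$ has finite index, then the sum of $[P_x:Q_x]$ over representatives $x$ of the $Q$-orbits is $[P:Q]$.

The count gives $d(p^{-1}(f))=D$ for each $f\in V_2(\gL(G))$. Since $\chi(H_v)=d(v)\chi(G_v)$, we get
\begin{equation}\label{eq:weights}
w(v)=\frac{d(v)}{D}\,w(p(v)),
\end{equation}
and (C2) follows.

Fix $v\in V_2(\cT_G)$, which we also use to denote its $H$-orbit, and fix $t\in V_1(\gL(G))$. Let $E$ be the set of edges $e$ joining $v$ to a vertex $c_e$ in the orbit $t$. Both $d(c_e)[H_{c_e}:H_e]$ and $d(e)[G_{c_e}:G_e]$ equal $[G_{c_e}:H_e]$. Using the count for $H_v\leq G_v$, we obtain
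\begin{align*}
\sum_{c\in p^{-1}(t)}d(c)\,n(c,v)
&=\sum_{e\in H_v\backslash E}d(c_e)[H_{c_e}:H_e]
=\sum_{e\in H_v\backslash E}d(e)[G_{c_e}:G_e]\\
&=d(v)\sum_{e\in G_v\backslash E}[G_{c_e}:G_e]
=d(v)\,n(t,p(v)).
\end{align*}
By \eqref{eq:weights}, this is (C3) with $\ell(c)=d(c)/D$. The last claim follows from Proposition~\ref{prop:min}(2).
\end{proof}

\begin{lemma}\label{lem:realize}
Every weighted graph $\Delta$ is covered by $\gL(G)$ for some geometric amalgam of free groups $G$.
\end{lemma}

\begin{proof}
Choose a large integer $L$ so that each $Lw(f)$ is an even integer. For each $f\in V_2$ take an orientable surface with Euler characteristic $-Lw(f)$ and $2\sum_tn(t,f)$ boundary components. For each $t\in V_1$ take two circles, and attach $n(t,f)$ boundary components of the surface for $f$ to each of them. The weighted graph of the resulting $P$-manifold covers $\Delta$ with $\ell\equiv1/2$.
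\end{proof}

\subsection{Common covers}

The next construction uses all local identifications of two spaces at once, in the spirit of Leighton's theorem~\cite{leighton}. The method of assembling a cover from surfaces with prescribed boundary degrees is also used in \cite{stark17,dst}.

\begin{prop}\label{prop:common}
Let $X$ and $X'$ be standard $P$-manifolds. If $\gL(\pi_1X)$ and $\gL(\pi_1X')$ cover the same weighted graph $\Delta$, then $X$ and $X'$ have homeomorphic finite covers.
\end{prop}

\begin{proof}
Let $p$ and $p'$ be the coverings, with length functions $\ell$ and $\ell'$. In either space, let $E(c)$ be the set of boundary components attached to the circle $c$, and let $v(e)$ be the surface containing the boundary component $e$. Suppose $p(c)=p'(c')=t$. Call a bijection $\phi\colon E(c)\to E(c')$ \emph{compatible} if $p'(v(\phi e))=p(v(e))$ for all $e$. By (C1), the number of compatible bijections is $m_t=\prod_f n(t,f)!$.

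Define a finite bipartite graph $\Theta$, possibly disconnected and with multiple edges, as follows. The vertices of the first type are the tuples $\tau=(c,c',\phi,\epsilon)$, where $p(c)=p'(c')$, the bijection $\phi$ is compatible, and $\epsilon\in\{0,1\}$. The vertices of the second type are the pairs $(v,v')$ with $p(v)=p'(v')$. For each $\tau$ and each $e\in E(c)$, there is an edge $(\tau,e)$ from $\tau$ to $(v(e),v(\phi e))$. This definition is symmetric in $X$ and $X'$, since the edge can equally be labeled $(\tau,\phi e)$. Because of $\epsilon$, each vertex $(v,v')$ has even valence.

For $\tau$ over $t$ and $(v,v')$ over $f$, put
\[ d(\tau)=\frac{D\,\ell'(c')}{2m_t},\qquad d(v,v')=\frac{D\,w(v')}{w(f)},\qquad
d'(\tau)=\frac{D'\ell(c)}{2m_t},\qquad d'(v,v')=\frac{D'w(v)}{w(f)}. \]
Here $D$ and $D'$ are positive integers chosen so that $D\chi(X)=D'\chi(X')$ and all these numbers are even integers.

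Fix $(v,v')$ over $f$ and a boundary component $e$ of $X_v$, attached to a circle $c$ over $t$. For each $c'$ over $t$, exactly $m_t\,n(c',v')/n(t,f)$ compatible bijections satisfy $v(\phi e)=v'$. So the sum of $d(\tau)$ over the edges of the form $(\tau,e)$ at $(v,v')$ is
\[ \sum_{p'(c')=t}2m_t\,\frac{n(c',v')}{n(t,f)}\cdot\frac{D\,\ell'(c')}{2m_t}
=\frac{D\,w(v')}{w(f)}=d(v,v'), \]
by (C3) for $p'$. Both $d(v,v')$ and the valence of $(v,v')$ are even. Hence Lemma~\ref{lem:neumann} provides a connected cover $Y_{(v,v')}\to X_v$ of degree $d(v,v')$ with one boundary component for each edge $(\tau,e)$ at $(v,v')$, covering $e$ with degree $d(\tau)$.

Let $Y_\tau$ be the connected $d(\tau)$-fold cover of the circle $X_c$. Attach the boundary component $(\tau,e)$ to $Y_\tau$ by an isomorphism of covers of $X_c$. The edges at $\tau$ correspond bijectively to $E(c)$, so the resulting space $Y$ is a finite cover of $X$. In the same way, $d'$ gives a finite cover $Y'$ of $X'$. Both have underlying graph $\Theta$, and their attaching maps preserve the lifted orientations.

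Since $\chi(X_v)=w(v)\chi(X)$, and likewise for $X'$, we have
\[ \chi(Y_{(v,v')})=D\chi(X)\,\frac{w(v)w(v')}{w(f)}
=D'\chi(X')\,\frac{w(v)w(v')}{w(f)}=\chi(Y'_{(v,v')}). \]
So there are orientation-preserving homeomorphisms $Y_{(v,v')}\to Y'_{(v,v')}$ that respect the labeling of boundary components by edges of $\Theta$. Choose orientation-preserving homeomorphisms $Y_\tau\to Y'_\tau$ as well. Any two orientation-preserving homeomorphisms between two circles are isotopic, so after adjusting the surface maps in collars, all these maps fit together to a homeomorphism $Y\to Y'$. Restricting to a component gives connected covers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The graph $\gL(H)$ depends only on the isomorphism type of $H$. So commensurable groups have isomorphic minimal graphs, by Lemma~\ref{lem:subgroup}. Conversely, suppose $\cM(G)\cong\cM(G')$. By Lemmas~\ref{lem:standard} and~\ref{lem:subgroup}, we may assume that $G$ and $G'$ are fundamental groups of standard $P$-manifolds. Their weighted graphs both cover $\cM(G)$, so the groups are commensurable by Proposition~\ref{prop:common}. The remaining claims follow from Lemma~\ref{lem:realize} and Proposition~\ref{prop:min}.
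\end{proof}

\section{Characterization up to commensurability and quasi-isometry}\label{sec:char}

\subsection{Obstructions}

Let $p\colon\gL\to\Delta$ be a folding. An edge $tf$ of $\Delta$ is \emph{split} if every vertex of $p^{-1}(t)$ has at least two neighbors in $p^{-1}(f)$. The next lemma is the argument of \cite[Lemmas~4.1 and~4.3]{stark18}.

\begin{lemma}\label{lem:obstruct}
If $p\colon\gL\to\Delta$ is a folding and $\gL$ is a tree, then $\Delta$ is a tree and no two split edges face each other.
\end{lemma}

\begin{proof}
Suppose $\Delta$ contains an embedded cycle, or an embedded path with endpoints in $V_1$ whose first and last edges are split. Its preimage is a nonempty finite subgraph of $\gL$ in which every vertex has valence at least two. A tree has no such subgraph.
\end{proof}

A group in $\cC$ surjects onto the free fundamental group of its JSJ graph. So if $W\in\cC$ is torsion-generated, then its JSJ graph is a tree and coincides with $\gL(W)$, and the indices of $\gL(W)$ are the numbers $[W_c:W_e]$.

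We now restrict these indices for the right-angled Coxeter group $W$ with defining graph $\G$, using the following standard facts~\cite{davis}. Every finite subgroup of $W$ is conjugate into the subgroup generated by a clique, so it is a $2$-group and embeds in the abelianization. The centralizer of a generator is generated by that generator and its neighbors. For sets $S'$ and $S''$ of generators, $\la S'\ra\cap\la S''\ra=\la S'\cap S''\ra$. If $W$ is one-ended, then $\G$ is connected and no clique separates it. If $W$ is hyperbolic, then $\G$ has no induced square. The use of fixed subtrees in the next proof is due to Mihalik--Tschantz~\cite{mt}; for triangle-free graphs, compare the description of the JSJ tree by Dani--Thomas~\cite{danithomas}.

\begin{prop}\label{prop:racg}
Let $W\in\cC$ be a right-angled Coxeter group with defining graph $\G$.
\begin{enumerate}
\item Every index of $\gL(W)$ is a power of $2$.
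\item If $\G$ contains no triangle and no subdivided $K_4$, then at each $c\in V_1$ the indices are all equal to $1$ or all equal to $2$.
\end{enumerate}
\end{prop}

\begin{proof}
Each generator $s$ fixes a nonempty subtree $\cT^s$ of $\cT=\cT_W$, and the fixed subtrees of adjacent generators intersect. Choose a finite subtree $\cU$ that meets every $\cT^s$ and is minimal with this property. Since $s\cU$ meets $\cU$ for every generator $s$, the union $W\cU$ is connected. So $W\cU=\cT$, and it suffices to consider edges of $\cU$. For a vertex or edge $x$ of $\cU$, let $S_x$ be the set of generators fixing $x$.

Let $e=cv$ be an edge of $\cU$, with $c\in V_1(\cT)$. If $s\notin S_e$, then $\cT^s$ lies on one side of $e$, and we say that $s$ lies on that side. Generators on opposite sides are not adjacent. Each side contains a generator, since otherwise we could delete $e$ and that side from $\cU$. Thus $S_e$ separates $\G$. For each component of $\G-S_e$, the vertices of $S_e$ adjacent to that component also separate $\G$. Therefore
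\begin{equation}\label{eq:nbrs}
\text{each component of $\G-S_e$ is adjacent to two non-adjacent vertices of $S_e$.}
\end{equation}

Let $a,b\in S_e$ be non-adjacent, and let $r\colon W\to\la a,b\ra\cong D_\infty$ be the retraction that kills the other generators. Put $K_c=W_c\cap\ker r$ and $K_e=W_e\cap\ker r$. Then $W_c=K_c\rtimes\la a,b\ra$ and $W_e=K_e\rtimes\la a,b\ra$. Since these groups are two-ended, $K_c$ and $K_e$ are finite. They are the maximal finite normal subgroups of $W_c$ and $W_e$, so they do not depend on our choices. The index $[W_c:W_e]=|K_c|/|K_e|$ is a power of $2$, which proves (1).

Now assume the hypothesis of (2). The generators $a$ and $b$ normalize $K_c$, which embeds in the abelianization of $W$, so they centralize it. Hence $K_c$ lies in the subgroup generated by the common neighbors of $a$ and $b$. There is at most one common neighbor $z$, because $\G$ has no triangles or induced squares. So $|K_c|\leq2$, and it remains to show that $K_e$ is trivial.

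Suppose instead that $K_e=\la z\ra$. Then $\la z\ra$ is the kernel of the action of $W_v$ on $\Hy^2$. So $z$ is central in $W_v$, and $K_{e'}=\la z\ra$ for every edge $e'$ at $v$. Let $e_1,\dots,e_k$ be the edges of $\cU$ at $v$. Each $S_{e_i}$ contains a non-adjacent pair $a_i,b_i$, and its other elements lie in $K_{e_i}$. Thus $S_{e_i}=\{a_i,b_i,z\}$. The pairs $\{a_i,b_i\}$ are distinct, since distinct peripheral subgroups have finite intersection.

Let $A=S_v-\{z\}$. Every element of $A$ is adjacent to $z$, so no two elements of $A$ are adjacent. Also $|A|\geq3$. This is clear if $k\geq2$. If $k=1$, then $v$ is a leaf of $\cU$, so a generator on the $v$-side of $e$ lies in $S_v-S_e$. Let $\Omega$ be the graph with vertex set $A$ and edges $a_ib_i$ for $1\leq i\leq k$.

Every generator outside $S_v$ lies on the far side, seen from $v$, of exactly one $e_i$, and its neighbors lie on that side or in $S_{e_i}$. Let $y\in A$. The clique $\{y,z\}$ does not separate $\G$, so any two elements of $A-\{y\}$ are joined by an embedded path in $\G-\{y,z\}$. Consecutive visits of this path to $A$ form one of the pairs $\{a_i,b_i\}$. Hence $\Omega-y$ is connected for every $y$, and since $|A|\geq3$, the graph $\Omega$ contains an embedded cycle of length at least three. By \eqref{eq:nbrs}, each edge $a_ib_i$ of this cycle can be replaced by an embedded path in $\G$ whose interior lies on the far side of $e_i$. These interiors are disjoint. We obtain an embedded cycle in $\G-\{z\}$ through at least three neighbors of $z$. So $\G$ contains a subdivided $K_4$, a contradiction.
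\end{proof}

\subsection{Construction}

We first adapt the vertex splitting of \cite[Section~4.2]{stark18} so that it respects weights.

\begin{lemma}\label{lem:unfold}
Let $\Delta$ be a weighted tree. For each edge $e$, let $r(e)$ be a positive divisor of its index $n(e)$, and suppose that no two edges with $r>1$ face each other. Then $\Delta$ is covered by a weighted tree $\gL$ in which every edge over $e$ has index $n(e)/r(e)$.
\end{lemma}

\begin{proof}
For an edge $e$ with $r(e)>1$, let $\Delta_e$ be the component of $\Delta-e$ containing the $V_1$-endpoint of $e$. If $\Delta_e$ and $\Delta_{e'}$ were disjoint, then $e$ and $e'$ would face each other. Pairwise intersecting subtrees of a finite tree have a common vertex, so we may root $\Delta$ at a vertex lying in every $\Delta_e$. Then on each edge with $r>1$ the $V_1$-endpoint is the parent.

Build $\gL$ outward from one copy of the root. If $e$ joins a parent $x$ to a child $y$, attach $r(e)$ new copies of $y$ to each copy of $x$, by edges of index $n(e)/r(e)$. The result is a finite tree, and its projection to $\Delta$ satisfies (C1). Let $R_x$ be the number of copies of $x$. Give each copy of $f\in V_2$ the weight $w(f)/R_f$, and each copy of $t\in V_1$ the length $1/R_t$. Then (C2) holds. For an edge $e=tf$, whichever endpoint is the parent, we have $R_f=r(e)R_t$, and each copy $v$ of $f$ has exactly one neighbor $c$ over $t$. Thus
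\[ \ell(c)\,\frac{n(c,v)}{w(v)}=\frac1{R_t}\cdot\frac{n(e)}{r(e)}\cdot\frac{R_f}{w(f)}=\frac{n(e)}{w(f)}, \]
which is (C3).
\end{proof}

\begin{prop}\label{prop:coxeter}
Let $\gL$ be a weighted tree.
\begin{enumerate}
\item There is a Coxeter group $W\in\cC$ with $\gL(W)\cong\gL$.
\item If all indices are powers of $2$, then $W$ can be taken right-angled.
\item If at each $c\in V_1$ the indices are all $1$ or all $2$, then $W$ can be taken right-angled with no triangle and no subdivided $K_4$ in its defining graph.
\item If all indices are $1$, then $\gL\cong\gL(G)$ for a geometric amalgam of free groups $G$ whose JSJ graph is a tree.
\end{enumerate}
\end{prop}

\begin{proof}
A \emph{special subgroup} of a Coxeter group is one generated by a subset of the Coxeter generators. We first assign a finite Coxeter group $K_x$ to each vertex $x$ so that, for each edge $cv$, the group $K_v$ is a special subgroup of index $n(c,v)$ in $K_c$. For each edge $e$, of index $n$, choose a finite Coxeter group $P_e$ with a special subgroup $Q_e$ of index $n$. For (1) take $P_e=\Sym(n)$ and $Q_e=\Sym(n-1)$. For (2), where $n=2^j$, take $P_e=(\Z/2)^j$ and $Q_e=1$. Put $K_x=\prod_eK_{x,e}$, where $K_{x,e}=P_e$ if $x$ is in the component of $\gL-e$ containing the $V_1$-endpoint of $e$, and $K_{x,e}=Q_e$ otherwise. The groups at the two ends of $e$ differ only in the factor for $e$, as required. For (3) we instead take every $K_v$ trivial, and $K_c$ of order $1$ or $2$ according to the indices at $c$.

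Choose a large integer $L$ so that each $Lw(v)$ is an integer. For $v\in V_2$, take a right-angled hyperbolic polygon with $m_v=4+4|K_v|Lw(v)$ sides. Mark one side for each neighbor of $v$, leaving at least four unmarked sides between consecutive marked ones. Let $J_v$ be the right-angled Coxeter group generated by the reflections in the unmarked sides. It is a bounded Fuchsian group whose convex core is the polygon, with the unmarked sides as mirrors, and $\chi(J_v)=1-m_v/4$. Its conjugacy classes of peripheral subgroups correspond to the marked sides. Each is represented by the infinite dihedral group generated by the reflections in the two sides next to the marked side.

Define a tree of groups over $\gL$ with vertex groups
\[ W_v=J_v\times K_v,\qquad W_c=\la a_c,b_c\ra\times K_c,\qquad\text{where }\la a_c,b_c\ra\cong D_\infty. \]
The group of the edge $cv$ is $\la a_c,b_c\ra\times K_v$. It embeds in $W_v$ by sending $a_c$ and $b_c$ to the two reflections next to the side marked by $c$. Let $W$ be the fundamental group of this tree of groups. Each edge group is a special subgroup at both ends, with generators sent to generators. So the union of the Coxeter presentations of the vertex groups is a Coxeter presentation of $W$, right-angled in cases (2) and (3). The action on the Bass--Serre tree is admissible, the group of the edge $cv$ has index $n(c,v)$ in $W_c$, and $\chi(W_v)=-Lw(v)$. By Lemma~\ref{lem:standard}, $W\in\cC$ and $\gL(W)\cong\gL$.

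In case (3), the defining graph consists of paths of length at least three between vertices of the form $a_c$ or $b_c$, together with one path of length two from $a_c$ to $b_c$ whenever $|K_c|=2$. It has no triangle. After adding all the edges $a_cb_c$, it can be built from a cycle by repeatedly gluing on a new cycle along a single edge. Such a graph is series-parallel, so it contains no subdivided $K_4$.

For (4), take the $P$-manifold over $\gL$ whose surfaces have Euler characteristics $-Lw(v)$, using a non-orientable surface where parity requires it.
\end{proof}

\subsection{Characterization}

\begin{proof}[Proof of Theorems~\ref{thm:comm} and~\ref{thm:qi}]
For Theorem~\ref{thm:comm}, let $\Delta=\cM(G)$ and let \emph{equivalent} mean commensurable. For Theorem~\ref{thm:qi}, let $\Delta=\cB(G)$, with arbitrary weights, and let \emph{equivalent} mean quasi-isometric. In both settings the following hold.
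\begin{itemize}
\item[(a)] If $W$ is equivalent to $G$, then $W\in\cC$ and $\gL(W)$ folds onto $\Delta$.
\item[(b)] If $W\in\cC$ and $\gL(W)$ covers $\Delta$, then $W$ is equivalent to $G$.
\end{itemize}
For commensurability these follow from Theorem~\ref{thm:class} and Proposition~\ref{prop:min}, and for quasi-isometry from Theorem~\ref{thm:mcm} and Lemma~\ref{lem:fold}.

\emph{Necessity.} Coxeter groups are torsion-generated, and a torsion-generated group in $\cC$ has a tree as its JSJ graph. So in every part, $G$ is equivalent to a group $W$ for which $\gL(W)$ is a tree. By (a) and Lemma~\ref{lem:obstruct}, $\Delta$ satisfies (T), and of any two edges facing each other at least one, say $tf$, is not split. By (C1), we then have $n(t,f)=n(c,v)$ for some edge $cv$ over $tf$.

In part (2), this index is a power of $2$ by Proposition~\ref{prop:racg}(1), so (R) holds. In part (3), Proposition~\ref{prop:racg}(2) shows that either $n(t,f)=1$, or $n(t,f)=2$ and all indices at $c$ equal $2$. In the latter case all indices at $t$ are even by (C1). Either way $tf$ has reduced index $1$, so (S) holds. In part (4), all indices of $\gL(W)$ are $1$, so (A) holds.

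\emph{Sufficiency.} Define $r$ on the edges of $\Delta$ as follows. Under (T), let $r\equiv1$. Under (R), let $r(e)=1$ if $n(e)$ is a power of $2$, and $r(e)=n(e)$ otherwise. Under (S), let $r(e)$ be the reduced index. Under (A), let $r(e)=n(e)$. In each case Lemma~\ref{lem:unfold} gives a weighted tree $\gL$ that covers $\Delta$ and satisfies the hypothesis of the corresponding part of Proposition~\ref{prop:coxeter}. The group provided by that proposition is equivalent to $G$ by (b).
\end{proof}

\begin{example}\label{ex:counter}
Form a graph $\G$ from four vertices $a_1,b_1,a_2,b_2$ by adding the following paths, with disjoint interiors:
\begin{itemize}
\item one path of length $3$ from $a_1$ to $a_2$, and one from $b_1$ to $b_2$;
\item paths of lengths $2$ and $3$ from $a_1$ to $b_1$;
\item paths of lengths $2$, $3$ and $3$ from $a_2$ to $b_2$.
\end{itemize}
The right-angled Coxeter group $W$ defined by $\G$ splits as in the proof of Proposition~\ref{prop:coxeter}(3), with one decagon and three pentagons. So $W\in\cC$, and $\gL(W)$ has edges $c_1v$, $c_1v_1$, $c_2v$, $c_2v_2$ and $c_2v_3$, all of index $2$. The lifts of $c_1$ and $c_2$ have valences $4$ and $6$, and only the lifts of $v$ are adjacent to both kinds. Hence $c_1v$ and $c_2v$ map to edges of index $2$ in $\cB(W)$ that face each other.

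Thus $W$ violates Condition (M2) of \cite[Theorem~1.1]{stark18}, as does any geometric amalgam of finite index in $W$. The discrepancy arises in \cite[Definition~3.4 and Lemma~4.3]{stark18}, where an edge $e$ of the JSJ graph is taken to contribute $1$, rather than $[G_c:G_e]$, to the valence of a lift of $c$.
\end{example}

\begin{example}\label{ex:notracg}
Let $\gL$ be the path $c_1,v,c_2$ with indices $3$ and $5$, and let $W$ be the Coxeter group given by Proposition~\ref{prop:coxeter}(1). The lifts of $c_1$ and $c_2$ have different valences, so $\cB(W)$ is the same indexed path. It fails (R), so $W$ is not quasi-isometric to any right-angled Coxeter group.
\end{example}

\begin{remark}\label{rem:induced}
In \cite[Question~1.3]{dst} the defining graphs are parenthetically restricted to a class of triangle-free graphs with no \emph{induced} subdivided $K_4$. Theorem~\ref{thm:comm}(3) excludes all subdivided $K_4$ subgraphs, a formulation that also appears in \cite{danithomas}. The two restrictions differ, as a wheel with four spokes and a subdivided rim shows. For the version with induced subgraphs, Theorem~\ref{thm:comm} shows that (S) is sufficient and (R) is necessary; we do not determine the exact condition.
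\end{remark}

\section{Commensurability classes within a quasi-isometry class}\label{sec:many}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $G\in\cC$ and $\cB=\cB(G)$. If a weighted graph $\gL$ folds onto $\cB$, then Lemmas~\ref{lem:realize} and~\ref{lem:fold} give a group $G'$ quasi-isometric to $G$ with $\cM(G')\cong\gL_{\min}$. By Theorems~\ref{thm:class} and~\ref{thm:comm}, it suffices to obtain in this way infinitely many non-isomorphic minimal graphs that are not trees.

Suppose first that every index of $\cB$ is $1$. Then every vertex of $V_1$ has at least three neighbors. If $\cB$ were a tree, the second vertex of a longest embedded path would lie in $V_1$ and be adjacent to two leaves. Merging these leaves and adding their indices would give a non-injective folding, contrary to Lemma~\ref{lem:fold}. So $\cB$ is not a tree. By the same lemma, every choice of weights makes $\cB$ minimal. Since $|V_2|\geq3$, there are infinitely many choices up to isomorphism.

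Now suppose $n(t_0,f_0)\geq2$ for some edge of $\cB$. Let $\nu=\max_t n(t,V_2)$ and let $m>\nu$. Define $\gL_m$ as follows. Its vertices of the second type are the pairs $(f,i)$ with $f\in V_2(\cB)$ and $1\leq i\leq m$. It has a vertex of the first type for each $t\in V_1(\cB)$ and each family of subsets $I_f\subset\{1,\dots,m\}$ with $|I_f|=n(t,f)$. This vertex is joined to each $(f,i)$ with $i\in I_f$ by an edge of index $1$. The projection to $\cB$ satisfies (C0) and (C1). Any two vertices over $f_0$ have a common neighbor, and every vertex can be joined to one of them by lifting a path in $\cB$. So $\gL_m$ is connected. Give it weights proportional to distinct powers of $2$.

Let $q\colon\gL_m\to\Delta_m=(\gL_m)_{\min}$ be the quotient covering, with length function $\ell$. Let $TF$ be an edge of $\Delta_m$, and let $v$ be the heaviest vertex of the block $F$. Our choice of weights gives $w(v)>w(F)/2$. By (C3) and \eqref{eq:length},
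\[ \frac{n(T,F)}{2}<n(T,F)\,\frac{w(v)}{w(F)}=\sum_{c\in T}\ell(c)\,n(c,v)\leq1. \]
So every index of $\Delta_m$ is $1$. By (C1), $q$ is then injective on the neighbors of each vertex of the first type. Hence the $m$ vertices $q(f_0,i)$ are distinct and pairwise at distance two. If $\Delta_m$ were a tree, they would all be adjacent to a single vertex $T$. This is impossible, since $n(T,V_2)\leq\nu<m$ by (C1). Thus $\Delta_m$ is not a tree. It has at least $m$ vertices, so the graphs $\Delta_m$ fall into infinitely many isomorphism classes.
\end{proof}

\end{document}
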